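\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Ann}{\mathsf{A}}
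\newcommand{\sD}{\mathsf{D}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sz}{sz}

\title{$p$-adic hyperbolicity for varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $p$-adic form of the second main theorem conjectured by Griffiths and Vojta, for every smooth projective variety with a normal crossings divisor and every prime $p$. The inequality holds over all finite extensions $L$ of the base field at once, with a single exceptional set, and its error term is the different of $L$. It follows that the Green--Griffiths--Lang conjecture and a Borel extension theorem hold for all varieties of log general type over every closed subfield of $\C_p$ with finite different. Over $\C_p$ itself we obtain the Green--Griffiths--Lang conjecture, in all dimensions, for entire curves of small order. The proof replaces the derivatives in the theory of jet differentials by Teichm\"uller digits in Fontaine's ring $B_{\mathrm{dR}}^+$.
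\end{abstract}

\section{Introduction}

This paper establishes $p$-adic degeneracy and extension theorems for arbitrary varieties of log general type. Bakker, Oswal, Shankar and Yao \cite{BOSY} proved an extension theorem for Shimura varieties and geometric period images, using the crystalline local systems that these varieties carry. Over $\C$, such theorems are expected to depend only on the positivity of the log canonical bundle. Let $X$ be a smooth projective variety, $D$ a simple normal crossings divisor, and $H$ an ample line bundle.

\begin{conjecture*}[Green--Griffiths--Lang]
If $K_X+D$ is big, then all nonconstant entire curves in $X\setminus D$ lie in one proper closed subset.
\end{conjecture*}

This would follow from an inequality between characteristic and proximity functions, see \cite{Vojta}.

\begin{conjecture*}[Griffiths, Vojta]
For each $\eps>0$ there is a proper closed subset $Z\subset X$ such that $m_D(r)+T_{K_X}(r)\le \eps T_H(r)+O(1)$, for most radii $r$, for every entire curve not contained in $Z$.
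\end{conjecture*}

Let $K$ be a finite extension of $K_0=W(k)[1/p]$, with $k$ perfect, and let $C$ be the completion of $\overline K$. By a \emph{subfield} $L\subset C$ we always mean the completion of an algebraic extension of $K$. Its different is measured by
\[
\delta(L)=1+\sup\{v_p(\mathfrak D_{L_1/K_0}) : L_1\subset L\text{ finite over }K_0\}\in[1,\infty].
\]
For $a\in\Z_{\ge1}\cup\{\infty\}$, let $\Ann_a=\{p^{-a}\le|z|\le p\}$. This is a closed annulus or a closed disc, with marked point $z=1$. The quantities $T_{\mathcal L}(f)$ and $m_D(f)$ attached to a map $f:\Ann_a\to X^\an$ are recalled in Section \ref{sec:setup}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X/K$ be smooth, projective and geometrically connected, let $D$ be a simple normal crossings divisor, let $H$ be ample, and let $\eps>0$. There are a proper closed subset $Z\subset X$, defined over $K$, and a constant $c$ with the following property. Each $x\in (X\setminus Z)(C)$ has a neighbourhood $\mathcal N\subset X(C)$ and a constant $c_x$ such that
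\[
m_D(f)+T_{K_X}(f)\ \le\ \eps\,T_H(f)+c\,\delta(L)+c_x
\]
for every subfield $L$, every $a$, and every analytic map $f:\Ann_a\to X_L^\an$ over $L$ with $f(1)\in\mathcal N$.
\end{theorem}

When $K_X+D$ is big, the inequality bounds $T_H(f)$. This has the following consequences.

\begin{theorem}\label{thm:extension}
Suppose that $K_X+D$ is big. There is a proper closed subset $Z\subset X$, defined over $K$, such that the following hold over every subfield $L$ with $\delta(L)<\infty$, for analytic maps to $X\setminus D$ whose image is not contained in $Z$.
\begin{enumerate}
\item Every such map from the punctured disc $\sD^\times$ extends to a map $\sD\to X^\an_L$.
\item Every such map from $\A^{1,\an}$ is constant.
\item Every such map from the open unit disc has bounded characteristic function. If $L$ is discretely valued, it comes from a point of $X(\cO_L[\![z]\!][1/p])$.
\end{enumerate}
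\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $L/K_0$ is finite with ramification index $e$, then $\delta(L)\le 2+v_p(e)$ \cite[III, \S6]{Serre}. So $\delta(L)$ is finite for discretely valued $L$, and also for the completed maximal tame extension of $K$. Over $\Q_p$, the fields with $\delta(L)=\infty$ are the deeply ramified ones \cite{CG}, which are the perfectoid subfields of $\C_p$.
\item There is no condition on $p$ or on the reduction of $X$. In particular, the one-variable case of \cite[Theorem 1.1]{BOSY} holds at every prime and without a good reduction hypothesis (Corollary \ref{cor:period}).
\item The term $\delta(L)$ plays the role of the discriminant in Vojta's conjecture for algebraic points, and the degree of $L$ is not bounded. This uniformity is used in part (3) of Theorem \ref{thm:extension}, even for $L=\Q_p$, and in the next theorem.
\end{enumerate}
\end{remark}

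\subsection{Other results}

A disc over $C$ can be replaced by a disc over a finite extension of controlled degree. Theorem \ref{thm:main} therefore also applies to maps with arbitrary coefficients in $C$. For an entire curve $f$, let $T_f(r)$ be its characteristic function for an ample bundle.

\begin{theorem}\label{thm:Cp}
Let $X$ be a smooth projective variety of general type over $C$, for instance over $\C_p$. There are a proper closed subset $Z\subset X$ and a number $\varrho>0$ such that $Z$ contains every nonconstant analytic map $f:\A^{1,\an}_C\to X^\an$ with
\[
\liminf_{r\to\infty}\frac{\log T_f(r)}{\log r}<\varrho .
\]
In particular, $Z$ contains all nonconstant entire curves of order zero.
\end{theorem}

This falls short of the full Green--Griffiths--Lang conjecture over $\C_p$. We do not treat curves that have both large order and a perfectoid field of definition.

\subsection{Outline of proof}

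The essential case is $D=0$. Demailly \cite{Dem} showed that a variety of general type has many negatively twisted jet differentials, and these are small at the centre of a large disc. The classical obstacle is that their common zero locus can dominate $X$.

We use different jets. Put $\xi=p-[p^\flat]$. A disc over $L$ lifts to $B_{\mathrm{dR}}^+/\xi^{m+1}$ with denominators $p^{O(\delta(L))}$. Each lifted coordinate can be written as $\sum_j[s_j^\flat]\xi^j$, and the digits $s_j$ take the place of derivatives. Under a change of coordinates they transform like derivatives, up to carries of lower degree. The carries are not algebraic, but they can be approximated to any precision $p^M$ by algebraic functions whose growth does not depend on $M$.

A pencil of ramification divisors lets us work with only two charts, so the approximations need not satisfy a cocycle condition. Demailly's count then becomes the computation of the degree of a vector bundle on $\PP^1$. It produces a polynomial in the $p$-power roots of the digits, which is very small at the centre of any given disc that violates the inequality.

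Unlike derivatives, digits depend on choices. Changing the roots of $s_{j-1}$ translates $s_j$, and the Ax--Sen--Tate lemma shows that this translation cannot be undone. We use this to eliminate the digits one at a time by resultants. What remains is a polynomial in the coordinates of $X$ that nearly vanishes, to an order proportional to its degree, at all the given centres. A Schwarz lemma of Bombieri's type shows that such centres cannot be Zariski dense.

\subsection{Previous work}

Earlier non-archimedean results assume special geometry. Cherry \cite{Cherry} treats curves, Cherry--Ru \cite{CR} use symmetric differentials, and Sun \cite{Sun} studies moduli of curves. Extension theorems over discretely valued fields are proved in \cite{OSZ} for Shimura varieties of abelian type, in \cite{OP} for local Shimura varieties, and in \cite{BOSY} for all Shimura varieties and geometric period images at large primes.

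Over $\C$, Guo, Hou and Xie \cite{GHX} recently proved the Green--Griffiths--Lang conjecture for surfaces, and they record that it is open in higher dimension. They also report announcements of the Bombieri--Lang conjecture by OpenAI and by Alp\"oge with a collaborator. The former work uses \emph{Witt jets} and includes the non-density of rational curves on varieties of general type, so that special case of Theorem \ref{thm:Cp} is not new. We know this work only through such reports and use none of its results, but it suggested trying arithmetic jets here. Those jets go back to Buium \cite{Buium}.

Several other ideas are borrowed. The harmonic sum in Proposition \ref{prop:siegel} is that of \cite{GG,Dem}. Lemma \ref{lem:spread} rests on Ax's lemma \cite{Ax} and Tate's normalized traces \cite{Tate}. Lemma \ref{lem:izumi} is an estimate of Izumi's type, and Lemma \ref{lem:bombieri} is a $p$-adic substitute for the theorem of \cite{Bom}. The finite-dimensional model for discs in Proposition \ref{prop:descent} is adapted from Drinfeld's model for arcs \cite{Dr}.

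\subsection{Organization of the paper}

Section \ref{sec:setup} fixes notation and coordinates, and Section \ref{sec:digits} introduces digits. Sections \ref{sec:balls} and \ref{sec:elimination} prove the zero estimate. Section \ref{sec:aux} constructs the auxiliary function. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:extension} and \ref{thm:Cp} in Section \ref{sec:applications}.

\section{Notation and the general setup}\label{sec:setup}

We normalize $|p|=1/p$ and take logarithms to base $p$. The letter $\Omega$ denotes any complete algebraically closed extension of $C$. The norm of a tuple is the largest norm of an entry.

\subsection{Characteristic functions}

Let $\eta_+$ and $\eta_-$ be the Gauss points of $\Ann=\Ann_a$ of radii $p$ and $p^{-a}$. Put
\[
\oint u=\frac{a\,u(\eta_+)+u(\eta_-)}{a+1},
\]
which means $u(\eta_+)$ if $a=\infty$. For a unit $g$ on $\Ann$ we have $\oint\log|g|=\log|g(1)|$.

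Line bundles on $X$ carry fixed model metrics. Line bundles on $\Ann$ are trivial. If $e$ generates $f^*\mathcal L$ and $s_D$ is the canonical section of $\cO(D)$, set
\[
T_{\mathcal L}(f)=\log\|e(1)\|-\oint\log\|e\|,\qquad m_D(f)=-\oint\log\|s_D\circ f\|.
\]
Changing the metrics changes these by $O(1)$. For any effective divisor $D$ with $f(1)\notin D$, Jensen's formula gives
\begin{equation}\label{eq:FMT}
m_D(f)\le T_{\cO(D)}(f)-\log\|s_D(f(1))\|,
\end{equation}
with equality if $f$ avoids $D$. If $H$ is very ample and $\bff$ is a tuple of homogeneous coordinates for $f$ without common zero, then $T_H(f)=\oint\log|\bff|-\log|\bff(1)|\ge0$. For any $\mathcal L$ we have $T_{\mathcal L}(f)\le O(T_H(f)+1)$.

\subsection{Generic coordinates}\label{ss:generic}

Let $n=\dim X\ge1$. Replacing $H$ by a multiple, we assume that $\cJ=K_X+(n+1)H$ is ample and that the normal ring $\cS=\bigoplus_d H^0(X,dH)$ is generated by linear forms $e=(e_0,\dots,e_r)$. We call the grading of $\cS$ the \emph{weight}. The Jacobian of $n+1$ linear forms on the cone $\Spec\cS$ is a section of $\cJ$.

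Let $k'$ be an algebraic closure of $k(a_{ij})$, where the $a_{ij}$ are indeterminates, and let $K'=K\cdot W(k')[1/p]$. Put
\[
x_i=\sum_j[a_{ij}]e_j\qquad(0\le i\le n+1),\qquad x=(x_0,\dots,x_n).
\]
Let $J_0$ be the Jacobian of $x$, and $J_1$ the Jacobian of $(x_0,\dots,x_{n-1},x_{n+1})$. Write $D_0,D_1$ for their divisors.

Fix generating sections $\gamma_l$, defined over $K$, of some bundle $wH-\cJ$. Put $h_{il}=\gamma_lJ_i$ and $h=h_{00}h_{10}$. We metrize $\cJ$, and hence $K_X$, by $\|J_i\|=\max_l|h_{il}|/|e|^w$. After scaling the $\gamma_l$, the ring $\cS^\circ=\cO_{K'}[e]$ contains the $h_{il}$ and is preserved by the derivations $h\,\partial/\partial x_i$ for $i\le n$.

A map $f:\Ann\to X^\an$ is \emph{admissible} if it is the base change to $\widehat{LK'}$ of a map defined over a subfield $L\subset C$ with $\delta(L)<\infty$. This base change does not alter $\delta$, $T_{\mathcal L}$ or $m_D$.

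\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item The ring $\cS_{K'}$ is finite over $K'[x]$. The divisors of the $x_i$ are reduced and have no common components. The divisors $D_0$ and $D_1$ have no common component.
\item An admissible map $f$ avoids $D_0\cap D_1$, and $\log\|J_i\circ f\|(\eta_\pm)=O(1)$ uniformly in $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a fixed point of $X$, view $J_0$ and $J_1$ as polynomials in the coefficients of the $x_i$. They are two different maximal minors of a generic $(n+2)\times(n+1)$ matrix, so they are nonzero and coprime. Part (1) follows from this and Bertini's theorem.

Suppose that $f(z)\in D_0\cap D_1$ for a classical point $z$. Then the tuple $([a_{ij}])$ lies on a subvariety of codimension two defined over $\widehat{L(z)}$. This is impossible, since the residue field of $\widehat{L(z)}$ has transcendence degree at most one over $k$.

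Finally, expand $h_{il}=\sum_\alpha [a]^\alpha h_{il\alpha}$. Then $|h_{il}(\bff)|=\max_\alpha|h_{il\alpha}(\bff)|$ at $\eta_\pm$. For fixed $i$ the forms $h_{il\alpha}$ have no common zero on $X$, so the Nullstellensatz gives the bound.
\end{proof}

From now until the end of Section \ref{ss:disc}, we write $K,C,L$ for the enlarged fields. Implied constants may depend on $X$, $\eps$, these coordinates and the jet order $m$. Any further dependence is shown by a subscript.

\section{Teichm\"uller digits}\label{sec:digits}

\subsection{Period rings}

Fix $m\ge1$. A \emph{rooted} element of a ring is an element together with a compatible system of $p$-power roots. We fix roots of $p$.

Let $R\supset\cO_C$ be a normal domain with algebraically closed fraction field, in which $p$ is not a unit. Put $R^\flat=\varprojlim_{\mathrm{Frob}}R/p$. A rooted $b\in R$ has a Teichm\"uller lift $[b]\in W(R^\flat)$. Fontaine's map $\theta:W(R^\flat)\to\widehat R$ sends $[b]$ to $b$. It is surjective, and its kernel is generated by the nonzerodivisor $\xi=p-[p]$ \cite[\S3]{BMS}. Set
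\[
A(R)=W(R^\flat)/\xi^{m+1},\qquad B(R)=A(R)[1/p].
\]
The rings $A(R)/\xi^j$ are $p$-adically complete and $p$-torsion free. By Hensel's lemma, $B(R)$ is a $\overline K$-algebra. Since $[p]=p(1-\xi/p)$ is a unit in $B(R)$, the lift $[b]$ is defined for rooted $b\in R[1/p]$.

On $B_\Omega=B(\cO_\Omega)$ we use the submultiplicative norm $\|b\|=\inf\{p^i: i\in\Z,\ p^ib\in A(\cO_\Omega)\}$. It satisfies $|\theta(b)|\le\|b\|$, and $\|[y]\|\le p^{m+1}|y|$ for rooted $y\in\Omega$.

A \emph{partial expansion} of $b\in B_\Omega$ is a sequence of rooted \emph{digits} $b_0,\dots,b_j\in\Omega$ with $b\equiv\sum_{l\le j}[b_l]\xi^l$ modulo $\xi^{j+1}$. It can always be continued up to $j=m$. At each stage the next digit is determined, and its roots may be chosen freely. By induction, a full expansion satisfies
\begin{equation}\label{eq:digitsize}
\log\max_j|b_j|=\log\|b\|+O(1).
\end{equation}

Let $\zeta$ denote the element $1$, rooted by primitive roots of unity. There is $\omega\in C$ with $v_p(\omega)=1/(p-1)$ such that $[\zeta^\kappa]\equiv1+\kappa\omega\xi\pmod{\xi^2}$ for all $\kappa\in\Z_p$. So if $(b_0,\dots,b_j)$ is a partial expansion of $b$, then
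\begin{align}
&(b_0,\dots,b_{j-1},\,b_j+y)&&\text{is a partial expansion of } b+[y]\xi^j,\label{eq:move1}\\
&(b_0,\dots,\zeta^\kappa b_{j-1},\,b_j-\kappa\omega b_{j-1})&&\text{is a partial expansion of } b.\label{eq:move2}
\end{align}

The next lemma is the only source of the term $\delta(L)$.

\begin{lemma}\label{lem:lift}
Let $\delta=\lceil\delta(L)\rceil<\infty$ and $A^\delta(R)=A(R)[\xi/p^{2\delta}]$. This ring is $p$-adically complete and lies in $p^{-2m\delta}A(R)$. It contains $p/[p]$ as a unit. The $\overline K$-algebra structure of $B(R)$ induces a homomorphism $\cO_L\to A^\delta(R)$.
\end{lemma}

\begin{proof}
Only the last statement needs proof. By completeness we may assume that $L/K_0$ is finite. The residue field is algebraically closed, so $\cO_L=W(k)[\pi]$. Let $G$ be the minimal polynomial of $\pi$, and choose roots of $\pi$. Since $G'(\pi)$ divides $p^\delta$, there is $u\in A(R)$ with $uG'([\pi])\equiv p^\delta\pmod\xi$.

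Consider the polynomial $p^{-2\delta}G([\pi]+up^\delta y)$ in $y$. It has coefficients in $A^\delta(R)$, its constant term is nilpotent, and its linear coefficient is a unit. So it has a nilpotent root in $A^\delta(R)$. By the uniqueness in Hensel's lemma, $\pi\in A^\delta(R)$.
\end{proof}

\subsection{Algebraic approximation of carries}

Let $\cR$ be a normal $C$-algebra which is a domain with algebraically closed fraction field. A \emph{point} of $\cR$ is a $C$-algebra homomorphism $y:\cR\to\Omega$.

For a finite set $\cM\subset\cR$, let $\langle\cM\rangle$ be the set of $b\in\cR$ that satisfy an equation $b^l+c_1b^{l-1}+\dots+c_l=0$, with $c_i$ a form of degree $i$ in $\cM$ over $\cO_C$. Equivalently, $bu$ is integral over $\cO_C[\cM u]$, for an indeterminate $u$. This is an $\cO_C$-module, the operation is transitive, and $\langle\cM\rangle\langle\cM'\rangle\subset\langle\cM\cM'\rangle$. We have $|b|\le|\cM|$ for $b\in\langle\cM\rangle$ and every non-archimedean absolute value bounded by $1$ on $\cO_C$. The same inequality holds at every point.

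\begin{lemma}\label{lem:carry}
Let $\sigma=\sum_i n_i[b_i]\xi^{j_i}$ be a finite formal sum, with $n_i\in\Z$ and rooted $b_i\in\langle\cM\rangle$. For every $M$ there are rooted $\phi_0,\dots,\phi_m\in\langle\cM\rangle$ such that, at every point $y$,
\[
\Big\|\sigma(y)-\sum_j[\phi_j(y)]\xi^j\Big\|\le p^{-M}|\cM(y)|.
\]
\end{lemma}

\begin{proof}
Write $\sim$ for equality at all points up to an error of this form, where $M$ may be prescribed in advance. It suffices to treat $\sigma=\sum n_i[b_i]$ with $\theta(\sigma):=\sum n_ib_i=0$, and to find sums $\sigma',\sigma''$ without $\xi$ such that
\begin{equation}\label{eq:carry}
\sigma\sim\xi\sigma'+p\sigma'',\qquad\theta(\sigma'')=0.
\end{equation}
Indeed, iterating \eqref{eq:carry} removes the term in $p$. Hence any sum $\sigma$ without $\xi$ satisfies $\sigma\sim[\theta(\sigma)]+\xi\sigma'$, and the lemma follows by induction on the power of $\xi$.

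Addition of Witt vectors gives an identity $\sum n_i[y_i]=\sum_{l\ge0}p^l[S_l(y^{1/p^l})]$ over perfect rings. Here $S_l$ is an integral form of degree $p^l$, and $S_0=\sum n_iy_i$. For large $N$ put
\[
c_l=S_l\big(b^{1/p^{l+N}}\big)^{p^N}\in\langle\cM\rangle,
\]
and extend the evident $p^N$-th root to a system of roots.

We claim that $\sigma\sim\sum_{l\le N}p^l[c_l]$. By homogeneity it is enough to check this at points with $|\cM(y)|=1$. There the $p^N$-th roots of $[c_l]$ and of the $l$-th Teichm\"uller term in the identity agree modulo $(p,\xi)$. So the two elements agree modulo $(p,\xi)^{N+1}\subset p^{N+1-m}A(\cO_\Omega)$. This proves the claim.

Since $\sum n_ib_i=0$, the multinomial theorem gives $c_0/p\in\langle\cM\rangle$. Also $[c_0]=(p-\xi)[c_0/p]$. Thus $\sigma\sim\xi\sigma'+p\sigma''$. Applying $\theta$ at each point shows that $[\theta(\sigma'')]\sim0$. Subtracting this term from $\sigma''$ gives \eqref{eq:carry}.
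\end{proof}

\section{Polynomials that are small on balls}\label{sec:balls}

\begin{lemma}\label{lem:curve}
Let $\Gamma\subset\A^r_\Omega$ be an irreducible curve of degree $e$ through distinct points $y,y_1,\dots,y_N$, and let $\nu>e/N$. There is a constant $c$ such that, for all small $\rho$ and all polynomials $G$ of degree at most $d$,
\[
|G(y)|\le(c\rho^{-\nu})^d\,\sup\{|G(y')|: y'\in\Gamma(\Omega),\ |y'-y_i|\le\rho\text{ for some }i\}.
\]
\end{lemma}

\begin{proof}
Lift the points to the smooth projective model of $\Gamma$, and let $\Gamma_\infty$ be the divisor at infinity. Choose large integers $a,b$ with $e/N<a/b<\nu$. By Riemann--Roch there is a rational function $g$ with $\operatorname{div}g\ge b\Gamma_\infty-a\sum y_i$ and $g(y)=1$. Then $G^bg^d$ has poles only at the $y_i$.

Remove an open disc around each $y_i$, of radius a small fixed multiple of $\rho$ in a local parameter. On the Shilov boundary of the remaining affinoid, $|g|$ is at most a constant times $\rho^{-a}$. The maximum principle for $G^bg^d$ gives the result.
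\end{proof}

Let $\cS_l$, for $l\le\infty$, be the integral closure of $\cS_C$ in $\Frac(\cS_C)(x^{1/p^l})$. It is graded by weight.

\begin{lemma}\label{lem:izumi}
Let $|\cdot|_1$ and $|\cdot|_2$ be absolute values on $\cS_\infty$ that extend the Gauss norm of $C[x]$. If $G\in\cS_\infty$ is homogeneous of weight $w$, then $\log|G|_1\le\log|G|_2+O(w)$.
\end{lemma}

\begin{proof}
The Gauss norm extends uniquely to $C[x^{1/p^\infty}]$, so it has finitely many extensions to $\cS_\infty$. Fix a finite $l$ such that they are distinct on $\cS_l$. Each extension to $\cS_l$ then extends uniquely to $\cS_\infty$. By taking norms we may assume that $G\in\cS_l$. It is then a polynomial of degree $O(w)$ in fixed generators of $\cS_l$.

For large $\Omega$, the two absolute values come from $\Omega$-points $y_1,y_2$ of $\Spec\cS_l$. A point near $y_2$ still induces the Gauss norm on $C[x]$. The extensions are distinguished by finitely many functions, so such a point induces $|\cdot|_2$. Apply Lemma \ref{lem:curve}, with $\rho$ fixed, to an irreducible curve in $\Spec\cS_{l,\Omega}$ through $y_1$ and $y_2$.
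\end{proof}

\begin{lemma}\label{lem:bombieri}
Let $r\ge2$, let $\Sigma\subset\cO_C^r$ be Zariski dense, and let $\nu>0$. There are a finite set $\Sigma_0\subset\Sigma$ and $T_0\ge1$ with the following property. For $d>0$, no polynomial $G$ of Gauss norm $1$ and degree at most $d$ satisfies $\log|G|\le-\nu dT_0$ on all balls of radius $p^{-T_0}$ centred in $\Sigma_0$.
\end{lemma}

\begin{proof}
The grid $\{1,\dots,b\}^r\subset\PP^r$ is a complete intersection of forms of degree $b$, and it imposes independent conditions on forms of degree $rb$. By Bertini's theorem, $r-1$ general forms of degree $rb$ through it cut out a smooth curve. This curve is connected, being a complete intersection. These conditions are open. So a general set of $b^r$ points lies on an irreducible curve of degree $(rb)^{r-1}$.

Take $b$ with $(rb)^{r-1}/(b^r-1)<\nu/2$. Let $\Sigma_0$ consist of $b^r-1$ general points of $\Sigma$, and let $y\in\Omega^r$ induce the Gauss norm. For $G$ as in the statement, Lemma \ref{lem:curve} gives $1=|G(y)|\le(c\,p^{-\nu T_0/2})^d$. This is false for large $T_0$.
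\end{proof}

\section{Elimination of the digits}\label{sec:elimination}

Let $s_{ij}$, for $0\le i\le n$ and $0\le j\le m$, be variables with $s_{i0}=x_i$. Give $\cP=C[s_{ij}^{1/p^\infty}]$ its total degree and its Gauss norm $\|\cdot\|$. Its elements are functions of arrays of rooted elements.

\begin{definition}
Let $\tilde x\in B_C^{n+1}$ and $T\ge1$. The associated \emph{packet} is the set of arrays $(b_{ij})$ of rooted elements of $C$ such that
\[
\Big\|\sum_j[b_{ij}]\xi^j-\tilde x_i\Big\|\le p^{m+1-T}\qquad(0\le i\le n).
\]
It has \emph{centre} $\theta(\tilde x)$, \emph{depth} $T$, and \emph{height} $S=\max(1,\sup\log|b_{ij}|)$.
\end{definition}

The aim of this section is the following zero estimate.

\begin{theorem}\label{thm:zero}
For each $\nu>0$ there is $\nu'>0$ such that every Zariski dense $\Sigma\subset\cO_C^{n+1}$ admits a finite subset $\Sigma_0$ and a number $T_0$ with the following property. For each $y\in\Sigma_0$, take a packet of depth $T_y\ge T_0$ and height at most $\nu'T_y$, with centre within $p^{-T_0}$ of $y$. Then for $d>0$, no $Q\in\cP$ of norm $1$ and degree at most $d$ satisfies $\log|Q|\le-\nu dT_y$ on the packet at $y$ for every $y\in\Sigma_0$.
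\end{theorem}

\subsection{Twisted Galois orbits}

Let $\cH$ be the completion of $\Omega(V)$ for the Gauss norm, and put $\cH_\infty=\cH(V^{1/p^\infty})$. Let $\kappa:\Gal(\overline\cH/\cH)\to\Z_p$ be the Kummer character defined by $\zeta$. The formula
\[
g*\alpha=g(\alpha)+\kappa(g)\,\omega V
\]
defines an action on $\overline\cH$ by isometries, which preserves $\log^+|\alpha|$.

\begin{lemma}\label{lem:spread}
For all $\alpha,\alpha'\in\overline\cH$, the Haar average of $\log^+(1/|g*\alpha-\alpha'|)$ is at most $5$.
\end{lemma}

\begin{proof}
Let $N$ be the index of the open subgroup $G_r=\{g:|g*\alpha-\alpha|\le p^{-r}\}$. Let $\beta$ be the sum of $g*\alpha$ over a set of coset representatives. Then
\[
|g(\beta)-\beta+N\kappa(g)\omega V|\le p^{-r}\quad\text{for all }g.
\]
In particular, the conjugates of $\beta$ over the henselian field $\cH_\infty$ lie within $p^{-r}$ of $\beta$. By Ax's lemma \cite{Ax}, some $\beta'\in\cH_\infty$ satisfies $|\beta-\beta'|\le p^{p/(p-1)^2-r}\le p^{2-r}$.

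The elements $V^a$ with $a\in\Z[1/p]\cap[0,1)$ form an orthogonal basis of $\cH_\infty$ over $\cH$. The coefficient of $1$ in $g(\beta')-\beta'$ is zero. Taking $\kappa(g)=1$, we get $|N\omega|\le p^{2-r}$, and so $N\ge p^{r-3}$.

The set of $g$ with $|g*\alpha-\alpha'|\le p^{-r}$ is empty or a coset of $G_r$. The average is therefore at most $\int_0^\infty\min(1,p^{3-r})\,dr\le5$.
\end{proof}

\subsection{Resultants}

Order the variables $s_{ij}$ lexicographically in $(j,i)$. Given $Q\in\cP$ of norm $1$ with a degree bound $d>0$, call a packet \emph{$\nu$-small} for $(Q,d)$ if $S\le\nu T$ and $\log|Q|\le-\nu dT$ on it. It is then also $\nu_1$-small for any $\nu_1\le\nu$ with $S\le\nu_1T$.

\begin{proposition}\label{prop:eliminate}
For each $\nu\in(0,1]$ there is $\nu_1\in(0,\nu]$ with the following property. Suppose that $Q$ involves only the variables up to $Y=s_{ij}$, where $j\ge1$. Then there is a pair $(Q_1,d_1)$ involving only the variables before $Y$, such that every $\nu$-small packet for $(Q,d)$ with $S\le\nu_1T$ is $\nu_1$-small for $(Q_1,d_1)$.
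\end{proposition}

We would like to take the resultant of $Q$ and its transform under \eqref{eq:move2}. The two polynomials may nearly share roots close to $Y=\infty$, so we truncate first.

\begin{proof}
\emph{Step 1: preparation.} The roots of the last digit can be chosen freely. So we may replace $Q$ by its norm and assume that it is a polynomial in $Y$. Next we multiply by $Y^d$ and raise to a power. After dividing $\nu$ by $4$, we may assume that
\[
Q=\sum_{d/2\le k\le d}q_kY^k,
\]
where $d$ is divisible by $b=\lceil128/\nu\rceil$.

Let $V=s_{i,j-1}$. For a polynomial $q$ and $\kappa\in\Z_p$, let $q^\kappa$ be obtained by the substitution $(V,Y)\mapsto(\zeta^\kappa V,\,Y-\kappa\omega V)$. Take any array in a $\nu$-small packet, and let $Y_0$ be its $Y$-coordinate. Keep the earlier coordinates fixed. By \eqref{eq:move1} and \eqref{eq:move2},
\begin{equation}\label{eq:bothsmall}
\log|Q|\le-\nu dT\quad\text{and}\quad\log|Q^\kappa|\le-\nu dT\qquad\text{for }|Y-Y_0|\le p^{-T}.
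\end{equation}

Define $0=\varphi_0\le\varphi_1\le\dots\le\varphi_{b+1}=\infty$ by $p^{-\varphi_rd}=\max_{k\ge rd/b}\|q_k\|$. Call $r$ a \emph{jump} if $\varphi_r<\varphi_{r+1}$. For a jump $r$, put $l=(r+1)d/b$, so that $d/2<l\le2d$. With a parameter $\mu$, set
\[
q_\mu=\sum_{k<l}q_kY^k+\mu Y^l .
\]

\emph{Step 2: a lower bound.} Let $\tau_0=b^2(\varphi_r+1)$, and choose $\mu\in C$ with $|\mu|=p^{-\tau_0d}$. View $q_\mu$ as a polynomial of norm $1$ over $\cH_\infty$, taking for $\Omega$ a field that contains the other variables with their Gauss norm. Its roots $\alpha$ satisfy $\sum\log^+|\alpha|=\tau_0d$.

Some $k\ge l-d/b$ has $\|q_k\|=p^{-\varphi_rd}$. By the Newton polygon, at most $2d/b$ roots have $\log|\alpha|>\tau_0/b$. Hence
\[
\sum_{\alpha,\alpha'}\min(\log^+|\alpha|,\log^+|\alpha'|)\le \frac{l^2\tau_0}{b}+\frac{2d}{b}\,\tau_0d\le\frac{6\tau_0d^2}{b}.
\]
The roots of $q_\mu^{\kappa(g)}$ are the elements $g*\alpha$. For any $u,u'$ we have
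\[
\log|u-u'|-\log^+|u|-\log^+|u'|\ \ge\ -\log^+\frac1{|u-u'|}-2\min(\log^+|u|,\log^+|u'|).
\]
Summed over all pairs $(g*\alpha,\alpha')$, the left side is $\log\|\Res_Y(q_\mu,q_\mu^{\kappa(g)})\|$. By Lemma \ref{lem:spread}, there is $\kappa$ for which this is at least $-5l^2-12\tau_0d^2/b\ge-32\tau_0d^2/b$.

Fix this $\kappa$, and treat $\mu$ as a variable again. Write $\Res_Y(q_\mu,q_\mu^\kappa)=\sum_kR_k\mu^k$. Each $R_k$ has norm at most $1$ and degree at most $8d^2$. So there is an index $k$ with
\[
k\le 32d/b,\qquad\log\|R_k\|\ge-32b(\varphi_r+1)d^2 .
\]
Let $R^{(r)}$ be this $R_k$, scaled to have norm $1$. It does not depend on any packet.

\emph{Step 3: an upper bound.} Take an array in a $\nu$-small packet. Let $0<\tau\le\min(\nu T/2,\varphi_{r+1})$ and $|\mu|\le p^{-\tau d}$. Then $\|q_\mu-Q\|\le p^{-\tau d}$.

Specialize the variables before $Y$, and expand $q_\mu$ and $q_\mu^\kappa$ in powers of $Y-Y_0$. All coefficients are at most $p^{2Sd}$. By \eqref{eq:bothsmall} and Cauchy's estimate, those of index at most $\nu d/2$ are at most $p^{2Sd-\tau d}$. They fill at least $\nu d/2$ columns of the Sylvester matrix, which has size $2l\le4d$. Therefore
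\[
\log|\Res_Y(q_\mu,q^\kappa_\mu)|\le(8S-\nu\tau/2)\,d^2 .
\]
Cauchy's estimate in $\mu$, together with $32/b\le\nu/4$, gives
\begin{equation}\label{eq:Rr}
\log|R^{(r)}|\le\big(8S+32b(\varphi_r+1)-\nu\tau/4\big)d^2 .
\end{equation}

\emph{Step 4: conclusion.} Put $\gamma=\nu/(256b)$. Consider the $b+1$ intervals $(\gamma\tau,\tau]$ with $\tau=\gamma^a\nu T/2$ and $0\le a\le b$. One of them contains none of $\varphi_1,\dots,\varphi_b$. For that $\tau$ there is a jump $r$ with $\varphi_r\le\gamma\tau$ and $\varphi_{r+1}>\tau$. Then \eqref{eq:Rr} gives
\[
\log|R^{(r)}|\le\big(8S+32b-\gamma^b\nu^2T/16\big)d^2
\]
on the packet. For every other jump, $\log|R^{(r)}|\le8Sd^2$. Since $1\le S\le\nu_1T$, the product $Q_1=\prod_rR^{(r)}$ over all jumps, with $d_1=8(b+1)d^2$, works for small $\nu_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Apply Proposition \ref{prop:eliminate} $m(n+1)$ times, and then take the norm down to $C[x]$. This gives $\nu'>0$, depending only on $\nu,m,n$, and $G\in C[x]$ of norm $1$ and degree at most some $d'$, with $\log|G|\le-\nu'd'T_y$ on each packet. By \eqref{eq:move1}, this bound holds on the ball of radius $p^{-T_y}$ about the centre.

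The logarithm of the supremum of $|G|$ on concentric balls is convex in the logarithm of the radius, and it is $0$ at radius $1$. So $\log|G|\le-\nu'd'T_0$ on the ball of radius $p^{-T_0}$ about $y$. Choosing $\Sigma_0$ and $T_0$ by Lemma \ref{lem:bombieri} for $\nu'$ gives a contradiction.
\end{proof}

\section{The auxiliary function}\label{sec:aux}

For $i=0,1$, let $U_i=\Spec\cO_i$ be the punctured cone over $X_C\setminus D_i$. Let $U=U_0\cap U_1=\Spec\cO$. The functions $x$ are \'etale coordinates on $U_0$. The function
\[
t=\partial x_{n+1}/\partial x_n=J_1/J_0
\]
is nonconstant of weight $0$, and $\cO=\cO_0[t^{-1}]=\cO_1[t]$.

Write $s$ for the variables $s_{ij}$ with $j\ge1$, and give them weight $1$. Let $\cR$ be the integral closure of $\cO[s]$ in an algebraic closure of its fraction field. An element of $\cR$ has \emph{weight} $\chi\in\Z$ if its quotient by $x_0^\chi$ is algebraic over $C(X)(s/x_0)$. Nonzero elements of different weights are linearly independent over that field.

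Choose roots of all the $s_{ij}$ in $\cR$. By Lemma \ref{lem:generic} and Kummer theory, $\cQ=\cO_0\otimes_{C[x]}\cP$ is a subring of $\cR$. It is normal, being \'etale over $\cP$.

\subsection{Change of coordinates}

Choose homogeneous generators $g_b$ of $\cO$, defined over $K$, with $g_i=x_i$ for $i\le n+1$. By \'etaleness, for each $a>n$ there is a relation $F_a(g)=0$ over $K$, of the same weight as $g_a$, such that $(\partial_bF_a)(g)$ is $1$ for $b=a$ and $0$ for the other $b>n$. Let $E\ge1$ bound the total degrees of the $F_a$. It does not depend on $m$. Define the \emph{order} of a monomial in $g$ and $s$ additively, by
\[
\operatorname{ord}g_b=1,\qquad\operatorname{ord}s_{nj}=(7j-4)E,\qquad\operatorname{ord}s_{ij}=(7j-6)E\quad(i<n),
\]
for $j\ge1$.

\begin{proposition}\label{prop:transition}
For $1\le j\le m$ there is a finite set $\cM_j$ of scalar multiples of monomials in $g$ and $s$, of weight $1$ and order at most $(7j-5)E$, with the following property. For each $M$ there are rooted elements
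\[
s_0'=x_{n+1},\qquad s_j'=t\,s_{nj}+\phi_j,\qquad\phi_j\in\langle\cM_j\rangle,
\]
which approximate the digits of $x_{n+1}$ in this sense. Let $y$ be a point of $\cR$, and let $\iota:K[g]\to B_\Omega$ be a $K$-algebra homomorphism lifting $y$. Suppose that $\|\iota(g_b)\|\le\Gamma$ for all $b$, and that $\|\iota(x_i)-\sum_j[s_{ij}(y)]\xi^j\|\le p^{-M}$ for $i\le n$. If $M$ is large in terms of $\Gamma$, then
\[
\Big\|\iota(x_{n+1})-\sum_j[s_j'(y)]\xi^j\Big\|\le1 .
\]
\end{proposition}

\begin{proof}
We construct rooted elements $s_{aj}$ for all $a>n$, starting from $s_{a0}=g_a$. Suppose that this has been done below $j$, and put $\tilde g_b=\sum_{l<j}[s_{bl}]\xi^l$ for every $b$. Expand $F_a(\tilde g)$ modulo $\xi^{j+1}$, using fixed digit expansions of the coefficients of $F_a$. Lemma \ref{lem:carry} approximates the result by $\sum_{l\le j}[\psi_{al}]\xi^l$. Set
\[
s_{aj}=-\psi_{aj}-\sum_{i\le n}(\partial_iF_a)(g)\,s_{ij},
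\]
with any choice of roots.

Say that an element has order at most $w$ if it lies in $\langle\cM\rangle$, for a finite set $\cM$ of scalar multiples of monomials of order at most $w$, with $\cM$ independent of $M$. We show by induction that $s_{bj}$ has order at most $(7j-3)E$. A term of $F_a(\tilde g)$ is a constant times at most $E$ factors $s_{bl}$, with each $l<j$ and $\sum l\le j$. According as none, one, or at least two factors have $l\ge1$, its order is at most $E$, $(7j-9)E$, or $(7j-5)E$. So $\psi_{aj}$ has order at most $(7j-5)E$, and the induction continues. All the monomials involved have the weight of $g_a$. Since $(\partial_nF_{n+1})(g)=-t$, the element $s'_j=s_{n+1,j}$ has the stated form.

Now take $y$ and $\iota$. All the $s_{bl}(y)$ are bounded in terms of $\Gamma$. Write $o(1)$ for terms that tend to $0$ as $M\to\infty$, uniformly for fixed $\Gamma$. Assume inductively that $\iota(g_b)=\tilde g_b+\xi^jr_b+o(1)$, with $r_b$ bounded. From $F_a(\iota(g))=0$ we get
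\[
\sum_{l\le j}[\psi_{al}]\xi^l+\xi^j\sum_b(\partial_bF_a)(g)\,\theta(r_b)\equiv o(1)\pmod{\xi^{j+1}}.
\]
Successively, $\psi_{al}=o(1)$ for $l<j$. Also $\theta(r_i)=s_{ij}+o(1)$ for $i\le n$. The coefficient of $\xi^j$ now gives $\theta(r_a)=s_{aj}+o(1)$, which completes the induction.
\end{proof}

Let $s^{(0)}=s$, and let $s^{(1)}$ be obtained from $s$ by replacing each $s_{nj}$ with $s_j'$. For reasons of order, $\cM_j$ involves no $s_{nl}$ with $l\ge j$. So the substitution is triangular. It follows that $\cR$ is integral over $\cO[s^{(1)}]$. Moreover, a bound for $g$ and $s^{(1)}$ in an absolute value gives a bound for $s^{(0)}$ that is independent of $M$, and conversely.

\subsection{A vector bundle on the projective line}

\begin{proposition}\label{prop:siegel}
There are $m$, $\beta>0$ and an integer $c_0$ with the following property. For each $M$ and all large $d$, there are a nonzero $P\in\cR$ of some weight $\chi$, and an integer $N$, such that
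\begin{equation}\label{eq:N}
\frac{|\chi|}{n+1+\eps}+2\beta d\le N\le d .
\end{equation}
With $P_0=P$ and $P_1=t^NP$, every $h_{il}^{c_0d}P_i$ is integral over $C[x,s^{(i)}]$.
\end{proposition}

\begin{proof}
\emph{Step 1: a basis.} Consider the domain $C(t)[g,s,\phi]$, which has dimension $w=n+m(n+1)$. Give $\phi_j$ order $(7j-\frac92)E$. Refine the order to a monomial ordering, and take the basis of standard monomials. Every monomial is a combination of standard ones of the same weight and no larger order. The integral equation for $\phi_j$ shows that some power of $\phi_j$ is not standard.

The standard monomials form a finite disjoint union of sets of the form $\mu\cdot\{\text{monomials in }I\}$, with $I$ a set of generators (a Stanley decomposition). Each $I$ is algebraically independent over $C(t)$ and contains no $\phi_j$. The largest sets $I$ have $w$ elements. So they consist of all the variables $s$ and exactly $n$ of the $g_b$. The other sets contribute a vanishing proportion of the standard monomials of order at most $d$, as $d\to\infty$.

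\emph{Step 2: two lattices.} For a standard monomial $\mu$, let $\mu_g$, $\mu_s$ and $\mu_n$ be its degrees in the $g_b$, in all of $s$, and in the $s_{nj}$ with $j\ge1$. Let $\mu'$ be obtained by replacing each $s_{nj}$ with $s'_j$. Then $\mu'=t^{\mu_n}\mu+(\text{terms of lower order})$.

Choose $c_1$, independent of $m$ and $M$, such that $t^{c_1}g_b\in\cO_0$, $t^{-c_1}g_b\in\cO_1$, and the weights of the $g_b$ lie in $[-c_1,c_1]$. The exponents of the $\phi_j$ are bounded. So there is $c_2$, which may depend on $M$, such that
\[
\mu^{(0)}=t^{c_1\mu_g+c_2}\mu,\qquad\mu^{(1)}=t^{-c_1\mu_g-c_2}\mu'
\]
are integral over $\cO_0[s^{(0)}]$ and $\cO_1[s^{(1)}]$ respectively.

Let $\mu$ range over the standard monomials of weight $\chi$ and order at most $d$. The $\mu^{(0)}$ span a lattice over $C[t]$. The $\mu^{(1)}$ span a lattice over the local ring of $\PP^1$ at $t=\infty$, in the same vector space. Together they define a vector bundle $\mathcal E_\chi$ on $\PP^1$. The transition matrix is triangular, so
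\[
\deg\mathcal E_\chi=\sum_\mu e(\mu),\qquad e(\mu)=\mu_n-2c_1\mu_g-2c_2\le d.
\]

\emph{Step 3: the slope.} Put $\vartheta=1/(n+1+\eps)$. If $\mu$ has weight $\chi$, then
\[
e(\mu)-\vartheta|\chi|\ge\mu_n-\vartheta\mu_s-3c_1\mu_g-O_M(1).
\]
Among monomials of order at most $d$ in $w$ variables, the mean exponent of a variable $v$ is $d/((w+1)\operatorname{ord}v)+o(d)$. So the mean of the right side over all standard monomials of order at most $d$ is
\[
\frac d{w+1}\Big(\sum_{j=1}^m\frac{1-\vartheta}{(7j-4)E}-\sum_{j=1}^m\frac{n\vartheta}{(7j-6)E}-3c_1n\Big)+o(d).
\]
Since $1-\vartheta>n\vartheta$, the bracket tends to infinity with $m$. Fix $m$ so that it is at least $4$, and put $\beta=1/(w+1)$.

For large $d$, some nonzero $\mathcal E_\chi$ has slope at least $\vartheta|\chi|+3\beta d$. Let $N$ be the integer part of this slope. Then \eqref{eq:N} holds, and $\mathcal E_\chi(-N\infty)$ has a nonzero section $P$. Thus $P_0$ lies in the first lattice and $P_1$ in the second.

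\emph{Step 4: poles.} The element $P_0$ is integral over $\cO_0[s^{(0)}]$. The element $P_1$ becomes integral over $\cO_1[s^{(1)}]$ after multiplication by a polynomial in $1/t$ with nonzero constant term. It also does so after multiplication by a power of $1/t$, since it lies in $\cR$. So it is integral over $\cO_1[s^{(1)}]$.

Let $v$ extend the valuation of $\cS_C[s^{(i)}]$ along a component of the cone over $D_i$. All of $g$, $t^{\pm1}$, $s$, $s'$ and $\phi$ have $v\ge-O(1)$, independently of $M$. If $i=0$, then $v(t)<0$, and we expand $P_1$ in the second lattice. If $i=1$, then $v(t)>0$, and we expand $P_0$ in the first. In both cases the coefficients have $v\ge0$. So $v(P_i)\ge-O(d)$ once $d$ is large in terms of $M$. The ring $\cS_C[s^{(i)}]$ is normal and finite over $C[x,s^{(i)}]$, and the last assertion follows.
\end{proof}

\subsection{Uniform bounds}

Fix $m$ and $\beta$ as above. For a point $y$ of $\cR$ and $i=0,1$, put
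\[
\sz_i(y)=1+\log^+|(e,s^{(i)})(y)|+\log^+\frac1{\max_l|h_{il}(y)|}.
\]
The implied constants in the next statement do not depend on $M$.

\begin{proposition}\label{prop:Q}
For each $M$ there are integers $d\ge2/\beta$, $N$ and $\chi$ satisfying \eqref{eq:N}, an element $Q\in\cQ$ of weight $\chi$, and an element $Q^\natural\in\cP$ of norm $1$ and degree $O(d)$, with the following properties.
\begin{enumerate}
\item Every point of $\cQ$ above $U$ extends to a point $y$ of $\cR$ with
\[
\log|Q(y)|\le O(d)\sz_0(y),\qquad\log|(t^NQ)(y)|\le O(d)\sz_1(y).
\]
\item At every point of $\cQ$ we have $\log|Q^\natural|\le\log|Q|+O(d)(1+\log^+|(x,s)|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $G\in\cR$, let $\|G\|_i$ be the maximum of $|G|$ over all extensions of the Gauss norm of $C[x,s^{(i)}]$. If $G$ has weight $w$ and is integral over this ring, then its minimal polynomial has homogeneous coefficients. Hence
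\begin{equation}\label{eq:BW}
|G(y)|\le|(x,s^{(i)})(y)|^w\,\|G\|_i .
\end{equation}

Scale $P$ so that $\|P\|_0=1$. Applying \eqref{eq:BW} to the elements $h_{0l}^{c_0d}P$ gives $\log|P|\le O(d)\sz_0$. The extensions of the Gauss norm of $C[x,s^{(1)}]$ restrict to finitely many absolute values on $\cO$, so $\sz_0=O(1)$ at all of them. Therefore $\log\|P_1\|_1\le O(d)$. Applying \eqref{eq:BW} again gives $\log|P_1|\le O(d)\sz_1$.

The minimal polynomial of $P$ over $\Frac\cQ$ has coefficients $Q_l\in\cQ$ of weight $l\chi$. Take an extension of the Gauss norm of $C[x,s]$ with $|P|=1$. All conjugates of $P$ have absolute value at most $1$ there, so $|Q_l|=1$ for some $l\ge1$. Put $Q=Q_l$, and multiply $d$, $N$ and $\chi$ by $l$. Every point of $\cQ$ above $U$ has an extension $y$ with $|Q(y)|\le|P(y)|^l$. This proves (1).

The element $G=h^{c_0d}Q$ is integral over $C[x,s]$ and has weight $O(d)$. So it is a polynomial in the roots of $s$ with homogeneous coefficients in $\cS_\infty$. An extension of the Gauss norm takes $G$ to the largest absolute value of these coefficients. For one extension we have $\log|G|\ge-O(d)$. By Lemma \ref{lem:izumi}, this holds for all of them.

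The norm of $G$ from $\Frac\cQ$ to $\Frac\cP$, an extension of degree $\deg X$, therefore has Gauss norm at least $p^{-O(d)}$. Let $Q^\natural$ be this norm, scaled to have Gauss norm $1$. Bounding the other conjugates of $G$ by \eqref{eq:BW} proves (2).
\end{proof}

\section{Proof of the second main theorem}\label{sec:main}

\subsection{Restriction to a disc or an annulus}\label{ss:disc}

\begin{proposition}\label{prop:disc}
There is $\nu>0$ with the following property. Let $f$ be admissible over $L$, and let $\bx$ be a point of norm $1$ on the cone, lying over $f(1)$. Suppose that
\[
T_{K_X}(f)\ge2\eps T_H(f),\qquad\delta(L)-\log|h(\bx)|\le\nu T_H(f).
\]
Then there is a packet with centre $x(\bx)$, height $O(\delta(L))$ and depth $T\ge T_H(f)$, on which $\log|Q^\natural|\le-\nu dT$ for all sufficiently large $M$.
\end{proposition}

\begin{proof}
Write $\delta=\lceil\delta(L)\rceil$ and $T_H=T_H(f)$.

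\emph{Step 1: a family of lifts.} We can multiply $\bff$ by a monomial $p^iz^j$ so that $|\bff|\le1$ on $\Ann$ and $\oint\log|\bff|\ge-2$. To see this, round up the real exponent $j$ that would make the two boundary norms equal. Then $\log|\bff(1)|\ge-T_H-2$.

Let $\partial^\alpha$ denote partial derivatives with respect to $x$. By induction, $h^{2|\alpha|-1}\partial^\alpha$ preserves $\cS^\circ$ for $\alpha\ne0$. So Taylor's formula defines a ring homomorphism
\[
\cS^\circ\to\cO^\circ(\Ann_L)\langle u_0,\dots,u_n\rangle,\qquad
g\mapsto\sum_\alpha\frac{(p^2u)^\alpha}{\alpha!}\,(h^{3|\alpha|}\partial^\alpha g)(\bff).
\]
It is congruent to $g\mapsto g(\bff)$ modulo $p\,h(\bff)^2$, and it sends $x_i$ to $x_i(\bff)+p^2u_ih(\bff)^3$ for $i\le n$.

Let $R$ be the integral closure of $\cO^\circ(\Ann_C)$ in an algebraic closure of its fraction field. Choose a point $o:R\to\cO_C$ above $z=1$, and roots of $z$ that equal $1$ at $o$. The ring $\cO^\circ(\Ann_L)$ is topologically generated over $\cO_L$ by $pz$ and, if $a<\infty$, by $p^a/z$. By Lemma \ref{lem:lift}, the substitution $z\mapsto[z]$ maps it to $A^\delta(R)$. So every $u\in A(\cO_C)^{n+1}$ gives a homomorphism
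\[
\iota:\cS^\circ\to A^\delta(R).
\]
Its reduction $\theta\circ\iota$ is a map $\bff_u$ from $\Ann_C$ to the cone. By the congruence above, the functions $|e|$, $\|J_0\|$ and $\|J_1\|$ have the same pullback under $\bff_u$ as under $\bff$.

At a point above $\eta_\pm$, the element $[z]$ is a power of $p$ times a unit of $A^\delta(\cO_\Omega)$. Using Laurent expansions, we get
\begin{equation}\label{eq:boundarylift}
\log\|\iota(x_i)\|\le\log|\bff|+O(\delta)\qquad\text{above }\eta_\pm\quad(i\le n).
\end{equation}

\emph{Step 2: the packet.} Write $\bff(1)=\lambda\bx$, and choose roots of $\lambda$. Using the map $L\to B_C$, put $\tilde x_i=x_i(\bff(1))/[\lambda]$. Then $\log\|\tilde x_i\|\le O(\delta)$, and
\[
\iota(x_i)(o)/[\lambda]=\tilde x_i+u_i\,p^2h(\bff(1))^3/[\lambda].
\]
The inverse of the coefficient of $u_i$ has norm at most $p^{O(T_H)}$. Let $T$ be a large fixed multiple of $T_H$, and take the packet defined by $\tilde x$ and $T$. Its height is $O(\delta)$ by \eqref{eq:digitsize}. Every array $(b_{ij})$ in it is an expansion of $\iota(x)(o)/[\lambda]$ for some $u$. Fix such an array and such a $u$. All estimates below are uniform in these choices.

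We can find rooted $\mathsf s_{ij}\in R[1/p]$, with $\mathsf s_{i0}=x_i(\bff_u)$, such that
\[
\iota(x_i)\equiv\sum_j[\mathsf s_{ij}]\xi^j\pmod{p^MA(R)},\qquad \mathsf s_{ij}(o)=\lambda b_{ij}\ \text{ as rooted elements}.
\]
Indeed, each successive digit lies in $\widehat R[1/p]$. Approximate it closely by an element of $R[1/p]$, correct the value at $o$ by a small constant, and adjust the roots by roots of unity.

Let $j_0,j_1\in\cO(\Ann)$ represent $f^*J_0,f^*J_1$ in one generator of $f^*\cJ$. Evaluating $Q$ at $(\bff_u,\mathsf s)$ gives an element $q$ that is integral over $\cO(\Ann_C)[1/j_0]$. Put
\[
N'=N-\lceil\beta d\rceil,\qquad\Phi=q/j_0^{N'} .
\]

\emph{Step 3: the boundary.} At a point above $\eta_\pm$, rescale $(\bff_u,\mathsf s)$ so that $|e|=1$. By \eqref{eq:digitsize}, \eqref{eq:boundarylift} and Lemma \ref{lem:generic}, the rescaled point has $\sz_0=O(\delta)$ for large $M$. Proposition \ref{prop:Q} gives
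\begin{equation}\label{eq:outer}
\log|\Phi|\le\chi\log|\bff|-N'\log|j_0|+O(\delta d)\qquad\text{above }\eta_\pm .
\end{equation}

\emph{Step 4: the zeros of $j_0$.} For small $\rho$, the set $\{\|J_0\circ f\|<\rho\}$ is a finite union of small open discs that do not contain $1$. By Lemma \ref{lem:generic}, $|j_1|$ is bounded below near them, independently of $\rho$.

Consider a point above the boundary of one of these discs. There all the $\|\iota(g_b)\|$ are bounded in terms of $f$ and $\rho$, because $g_b$ is an element of $\cS$ divided by a power of $h_{0l}h_{1l'}$, for any $l,l'$. So if $M$ is large in terms of $f$ and $\rho$, Proposition \ref{prop:transition} applies to every extension $y$ of this point to $\cR$. Since $\iota(x_{n+1})\in A^\delta(R)$, it shows that $\log|s'_j(y)|\le O(\delta)$.

Hence $\sz_1(y)=O_f(1)$, independently of $\rho$. As $|\Phi|=|t^Nq|\,|j_1|^{-N}|j_0|^{\lceil\beta d\rceil}$, Proposition \ref{prop:Q} gives
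\[
\log|\Phi|\le O_f(d)+\beta d\log\rho .
\]
The right side of \eqref{eq:outer} is at least $-O_f(d)$. So we can choose $\rho$, depending only on $f$, such that the last bound is below both bounds in \eqref{eq:outer}. We then take $M$ large.

\emph{Step 5: the maximum principle.} Remove the discs from $\Ann_C$. The element $\Phi$ is integral over the remaining affinoid. Apply the maximum principle to $|\Phi|\,|z|^\gamma$, for rational $\gamma$ tending to the value that equalizes the two bounds in \eqref{eq:outer}. This shows that $\log|\Phi(o)|$ is at most the average $\oint$ of the right side of \eqref{eq:outer}.

Let $y$ be the point $(\bff_u(1)/\lambda,(b_{ij}))$ of $\cQ$, so that $q(o)=\lambda^\chi Q(y)$. By Lemma \ref{lem:generic}, we have $\log|j_0(1)|-\oint\log|j_0|\le-T_\cJ(f)+O(1)$. Therefore
\[
\log|Q(y)|\le\chi T_H-N'\big(T_{K_X}(f)+(n+1)T_H\big)+O(\delta d).
\]
By \eqref{eq:N}, we have $\chi\le(n+1+\eps)N'$ and $N'\ge\beta d/2$. Together with Proposition \ref{prop:Q}(2), this gives
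\[
\log|Q^\natural(b)|\le-\tfrac12\eps\beta d\,T_H+O(\delta d).
\]
Since $\delta\le2\nu T_H$ and $T=O(T_H)$, the proposition follows for small $\nu$.
\end{proof}

\subsection{The case $D=0$}

We return to the original fields $K$ and $C$. Fix a large constant $c$. Call $x\in X(C)$ \emph{bad} if there are maps $f_k$, over subfields $L_k$, with $f_k(1)\to x$ and
\[
T_{K_X}(f_k)-2\eps T_H(f_k)-c\,\delta(L_k)\to+\infty .
\]
The set of bad points is stable under $\Gal(\overline K/K)$, so its Zariski closure $Z$ is defined over $K$. Outside $Z$, the conclusion of Theorem \ref{thm:main} holds with $2\eps$ in place of $\eps$. It remains to show that $Z\ne X$.

For such a sequence, $T_H(f_k)\to\infty$ and $\delta(L_k)\le O(T_H(f_k))/c$ for large $k$. Let $\nu$ be as in Proposition \ref{prop:disc}. Let $\nu'$ be given by Theorem \ref{thm:zero}, applied to $\nu$ divided by the implied constant in $\deg Q^\natural=O(d)$. Choose $c$ so large that, when $h(x)\ne0$ and $k$ is large, Proposition \ref{prop:disc} applies to $f_k$ and gives a packet of height at most $\nu'T$.

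Suppose that $Z=X$, and pass to the enlarged field of Section \ref{ss:generic}. Let $\Sigma$ be the set of points $x(\bx)$, where $\bx$ has norm $1$, lies over a bad point, and satisfies $h(\bx)\ne0$. This set is Zariski dense in $\A^{n+1}$. Take $\Sigma_0$ and $T_0$ from Theorem \ref{thm:zero}.

For each point of $\Sigma_0$, choose one map far enough along its sequence that its packet has depth at least $T_0$ and centre within $p^{-T_0}$ of that point. Only finitely many maps have been chosen, so a single $M$ is large enough for all of them. The corresponding $Q^\natural$ is small on all these packets. This contradicts Theorem \ref{thm:zero}.\qed

\subsection{The general case}

Write $D=D^1+\dots+D^l$ with each $D^i$ smooth, and put $\lambda_i=-\log\|s_{D^i}\|\ge0$. Fix a large integer $e$. In $X\times\PP^1$, blow up $D^i\times\{\infty\}$. Then blow up the intersection of the newest exceptional divisor with the strict transform of $D^i\times\PP^1$, until $e$ blow-ups have been made. Call the result $Y_i$.

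Let $s$ and $w$ be local equations for $D^i$ and $\infty$. Along the $k$-th exceptional divisor they vanish to orders $k$ and $1$, and the discrepancy is $k$. So the relative canonical divisor is defined by the ideal $(s,w^e)$.

Since $D$ has normal crossings, $Y=Y_1\times_X\dots\times_XY_l$ is smooth. The map $Y\to X\times(\PP^1)^l$ is an isomorphism over $X\times\A^l$. Its relative canonical divisor $\Delta$ satisfies
\[
-\log\|s_\Delta\|=\sum_i\min(\lambda_i,\,e\log^+|y_i|)+O(1),
\]
where $y_i$ is the coordinate on the $i$-th line.

Apply the case already proved to $Y$, with an ample bundle $H_Y$ and a small $\eps'$. We get a closed subset $Z_Y$. Choose $b\in\cO_K^l$ with $X\times\{b\}\not\subset Z_Y$, and put $Z=D\cup\{x:(x,b)\in Z_Y\}$.

Given $f$ with $f(1)$ near $x\notin Z$, put $k_i^\pm=\lceil\lambda_i(f(\eta_\pm))/e\rceil$ and
\[
g_i=b_i+p^{-k_i^+}(pz)^N+p^{-k_i^-}(p^a/z)^N,
\]
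omitting the last term if $a=\infty$. For large $N$, the value $g_i(1)$ is as close to $b_i$ as we like, and $\log^+|g_i|(\eta_\pm)=k_i^\pm$. Thus $\sum_iT_{\cO(1)}(g_i)\le m_D(f)/e+O(1)$.

Let $F=(f,g_1,\dots,g_l):\Ann\to Y^\an$. It is defined over $L$, and $m_\Delta(F)=m_D(f)+O(1)$. By \eqref{eq:FMT},
\[
T_{K_Y}(F)\ge T_{K_X}(f)+(1-2/e)\,m_D(f)-O_x(1),\qquad m_D(f)\le O(T_H(f))+O_x(1).
\]
Take $H_Y$ to be the pullback of an ample bundle minus an effective exceptional divisor. Then $T_{H_Y}(F)\le O_e(T_H(f))+O_x(1)$. Choosing first $e$ large and then $\eps'$ small, the inequality for $F$ gives the inequality for $f$. This proves Theorem \ref{thm:main}.\qed

\section{Extension and degeneracy}\label{sec:applications}

\subsection{Proof of Theorem \ref{thm:extension}}

By Kodaira's lemma, $K_X+D-2\eps H$ is $\Q$-linearly equivalent to an effective divisor, for some rational $\eps>0$. Add its support and $D$ to the set $Z$ of Theorem \ref{thm:main}. If $f$ avoids $D$ and $f(1)$ is near $x\notin Z$, then \eqref{eq:FMT} and Theorem \ref{thm:main} give
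\begin{equation}\label{eq:schottky}
T_H(f)\le O(\delta(L))+O_x(1).
\end{equation}
In each of the three cases, choose an $L$-point of the source that is not mapped into $Z$, and use it as the marked point. We may take $H$ very ample.

(1) After rescaling, $f$ is defined on $0<|z|\le p$ and the marked point is $1$. The functions $\log|\bff|$ on the annuli $\Ann_a$ can be normalized to agree. Evaluating at the Gauss point of radius $p^{-r}$ gives a convex, piecewise linear function $u(r)$ with integer slopes. By \eqref{eq:schottky}, $u(a)\le O_f(a)$. So the slopes are bounded, and $u$ is affine on some interval $(r_0,\infty)$.

At a given point of this interval, some coordinate satisfies $\log|f_i|=u$. By convexity, equality holds on the whole interval. So near the puncture $f_i$ has no zeros and $|f_j/f_i|\le1$ for all $j$. Bounded functions extend across the puncture, and hence so does $f$.

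(2) By \eqref{eq:schottky}, homogeneous coordinates of $f$ are bounded entire functions. So they are constant.

(3) For $N$ prime to $p$, the closed disc of radius $p^{-1/N}$ is isomorphic to $\Ann_\infty$ over $L(p^{1/N})$. This field has $\delta\le\delta(L)+1$. So \eqref{eq:schottky} bounds the characteristic function independently of $N$. If $L$ is discretely valued, line bundles on the open disc are trivial \cite{Lazard}. Then $f$ has global homogeneous coordinates. They are bounded, so they lie in $\cO_L[\![z]\!][1/p]$.\qed

\begin{corollary}\label{cor:period}
Let $Y/K$ be a Shimura variety or a geometric period image, with torsion-free level structure as in \cite{BOSY}. For every $p$ and every $L$ with $\delta(L)<\infty$, each map $\sD^\times\to Y_L^\an$ extends to a map from $\sD$ to the Baily--Borel compactification.
\end{corollary}

\begin{proof}
Let $W\subset Y$ be the Zariski closure of the image over $K$. Enlarging $K$ inside $L$, we may assume that $W$ is geometrically irreducible. A resolution of $W$ carries a polarized variation of Hodge structure with generically immersive period map. So it is of log general type \cite{Zuo}. The map lifts to this resolution, and its image lies in no proper closed subset defined over $K$. Apply Theorem \ref{thm:extension} to a log smooth compactification that maps to the Baily--Borel compactification.
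\end{proof}

\subsection{Descent of discs}

We may now assume that $k$ is algebraically closed, since this does not change $C$.

\begin{lemma}\label{lem:integralpoint}
Let $V\subset\A^N_K$ be an integral variety with a point in $\cO_C^N$, and let $V'\subsetneq V$ be closed. Then $V\setminus V'$ has a point in $\cO_L^N$, for some $L$ with $[L:K]\le\deg V$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the closure of $V$ in $\PP^N_{\cO_K}$. Its special fibre has a $k$-point $v$ in $\A^N$. A general linear projection gives a finite surjection $\mathcal V\to\PP^{\dim V}_{\cO_K}$ of degree $\deg V$. Lift the image of $v$ to a $K$-point outside the image of $V'$. By going-down, some point above it specializes to $v$. This point is integral and has degree at most $\deg V$.
\end{proof}

For a map $f$ from a disc about $0$ to $X\subset\PP^r_K$, write $T_f(\rho)=\log|\bff|_\rho-\log|\bff(0)|$, where $|\cdot|_\rho$ is the Gauss norm of radius $\rho$.

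\begin{proposition}\label{prop:descent}
Let $x\in X(C)$, with a neighbourhood $\mathcal N$. Let $f:\{|z|\le p^2\}\to X_C^\an$ satisfy $f(0)=x$, and put $N=\lceil T_f(p^2)-T_f(1)\rceil$. There are a finite extension $L/K$ and a map $g:\{|z|\le1\}\to X_L^\an$ with
\[
g(0)\in\mathcal N,\qquad T_g(1)\ge T_f(1)-O(1),\qquad\delta(L)\le O(N)+O_{\mathcal N}(1).
\]
\end{proposition}

\begin{proof}
Let $s$ be the codimension of $X$. Consider forms $F_1,\dots,F_s$ over $\cO_K$ that vanish on $X$, and vectors $v_1,\dots,v_s\in\cO_K^{r+1}$, such that $\Delta=\det(\partial_{v_b}F_a)$ has positive degree. For any two points of $X$, some such $\Delta$ vanishes at neither, and finitely many choices suffice. Normalize $|\bff|_1=1$. By the Nullstellensatz on $X\times X$, one of these choices has $\Delta(x)\ne0$ and $|\Delta(\bff)|_1\ge p^{-c}$, where the integer $c$ depends only on $X$.

Choose $l\ge1$ such that every solution of $F=0$ within $p^{-l}$ of $x$ lies in $\mathcal N$. Choose a vector $\bx_1$ of norm $1$, over a finite extension $K_1/K$, that represents $x$ modulo $p^l$.

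Write $\Delta(\bff)=q\cdot u$, where $q$ is a polynomial with roots in $|z|\le p$, and $u$ is a unit on that disc with $u(0)=1$. Then $u\equiv1\pmod p$ on the unit disc. Jensen's formula gives $\deg q=O(N+1)$. Some coefficient $q_j$ has $|q_j|\ge p^{-c}$.

Divide $\bff$ by $q^2$ with remainder on $|z|\le p$. The quotient has norm at most $p^{N+2c}$ there. Truncating it in degree $N+2c+l$ gives a tuple of polynomials $\bg$ of degree $O(N+l)$, with $\bg\equiv\bff\pmod{p^lq^2\cO_C\langle z\rangle}$. We obtain an integral solution of the system
\begin{gather*}
\Delta(\bg)=q(1+pw),\qquad F_a(\bg)=p^lq^2w_a,\qquad q_jq'=p^c,\\
\bg(0)=p^{\lfloor T_f(1)\rfloor}\lambda\,(\bx_1+p^l\mathbf y).
\end{gather*}
The unknowns are $q'$, $\lambda$, $\mathbf y$, and the coefficients of the polynomials $\bg,q,w,w_a$. At our solution, $q$ and $\bg$ have no common root. So the resultant of $q$ and a suitable $K$-linear combination of the entries of $\bg$ is nonzero there.

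The system is defined over $K_1$. It has $O(N+l)$ equations, of degree $O(1)$. By B\'ezout's theorem and Lemma \ref{lem:integralpoint}, it has an integral solution with nonzero resultant over a field $L$ with $\log[L:K_1]=O(N+l)$. This gives the bound for $\delta(L)$. From now on, $\bg$ and $q$ refer to this new solution.

We have $F_a(\bg)\in p^l\Delta(\bg)^2\cO_L\langle z\rangle$. Newton's method, in Tougeron's form, gives an exact solution
\[
\bg'=\bg+\Delta(\bg)\sum_by_bv_b,\qquad y_b\in p^l\cO_L\langle z\rangle,
\]
of $F=0$. Moreover $\Delta(\bg')$ is $q$ times a unit of norm $1$. A zero of $\bg'$ would be a common root of $q$ and $\bg$, so there is none. Thus $\bg'$ defines a map $g$ to $\PP^r$.

The point $g(0)$ is within $p^{-l}$ of $x$. So $g(0)\in\mathcal N$, and $g$ maps a neighbourhood of $0$, hence the whole disc, into $X$. Finally, $|\bg'|_1\ge p^{-c}$ and $|\bg'(0)|\le p^{-\lfloor T_f(1)\rfloor}$. This gives the bound for $T_g(1)$.
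\end{proof}

\subsection{Proof of Theorem \ref{thm:Cp}}

Suppose first that $X$ is defined over $K$. Take $Z$ as in \eqref{eq:schottky}, with $D=0$. Let $f$ be a nonconstant entire curve not contained in $Z$. After a translation, $f(0)\notin Z$. For $r\in p^{\Z}$, apply Proposition \ref{prop:descent} to the disc of radius $p^2r$, and then apply \eqref{eq:schottky} to the resulting map $g$. We get
\[
T_f(r)\le c_3\big(T_f(p^2r)-T_f(r)\big)+O_f(1),
\]
where $c_3>0$ depends only on $X$. Since $T_f(r)\to\infty$, it follows that $T_f(p^2r)\ge(1+\frac1{2c_3})T_f(r)$ for all large $r\in p^\Z$. So the lower order of $f$ is at least $\varrho=\frac12\log(1+\frac1{2c_3})$.

In general, after a finite extension of $K$, there is a morphism $\pi:\mathcal X\to B$ of smooth, projective, geometrically connected $K$-varieties, such that $X$ is the fibre at a $C$-point over the generic point of $B$. We may assume that $\dim B>0$. For a sufficiently ample bundle $A$ on $B$, the class $K_{\mathcal X}+\pi^*A$ is big. So the double cover $\mathcal X'$ of $\mathcal X$, branched along the pullback of a general member of $|2A|$, is smooth and of general type.

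The variety $X$ embeds in $\mathcal X'_C$, and it lies in no proper closed subset defined over $K$. The exceptional set of $\mathcal X'$ therefore meets $X$ in a proper closed subset. The theorem for $X$ follows from the theorem for $\mathcal X'$.\qed

\begin{remark}
The growth hypothesis in Theorem \ref{thm:Cp} comes only from the B\'ezout bound in Proposition \ref{prop:descent}. To prove the full conjecture over $\C_p$ by this method, it would be enough to descend the disc of radius $r$ to a field with $\delta(L)=o(T_f(r))$, along some sequence of radii. We do not know whether this is possible.
\end{remark}

\begin{thebibliography}{BOSY25}

\bibitem[Ax70]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).

\bibitem[BOSY25]{BOSY} B. Bakker, A. Oswal, A. N. Shankar and Z. Yao, \emph{$p$-adic hyperbolicity for Shimura varieties and period images}, arXiv:2509.25461.

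\bibitem[BMS18]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Bom70]{Bom} E. Bombieri, \emph{Algebraic values of meromorphic maps}, Invent. Math. 10 (1970).

\bibitem[Bui96]{Buium} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82 (1996).

\bibitem[Che02]{Cherry} W. Cherry, \emph{Non-Archimedean big Picard theorems}, arXiv:math/0207081.

\bibitem[CR04]{CR} W. Cherry and M. Ru, \emph{Rigid analytic Picard theorems}, Amer. J. Math. 126 (2004).

\bibitem[CG96]{CG} J. Coates and R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).

\bibitem[Dem11]{Dem} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).

\bibitem[Dri02]{Dr} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

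\bibitem[GG80]{GG} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

\bibitem[GHX26]{GHX} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[Laz62]{Lazard} M. Lazard, \emph{Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet}, Publ. Math. IH\'ES 14 (1962).

\bibitem[OP25]{OP} A. Oswal and G. Pappas, \emph{$p$-adic Borel extension for local Shimura varieties}, arXiv:2502.14109.

\bibitem[OSZP23]{OSZ} A. Oswal, A. N. Shankar, X. Zhu and A. Patel, \emph{$p$-adic hyperbolicity for moduli spaces of abelian motives}, arXiv:2310.06104.

\bibitem[Ser79]{Serre} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[Sun20]{Sun} R. Sun, \emph{Non-archimedean hyperbolicity of the moduli space of curves}, arXiv:2009.13096.

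\bibitem[Tat67]{Tate} J. Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[Voj87]{Vojta} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Mathematics 1239, Springer, 1987.

\bibitem[Zuo00]{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).

\end{thebibliography}
\end{document}
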